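\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb{R}}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\na}{\mathbb{N}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\tP}{\widetilde P}
\newcommand{\tX}{\widetilde X}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Alph{ass}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Inverse spectral problem for Klein-Gordon operators]
{Gel'fand's inverse spectral problem for Klein-Gordon operators on globally hyperbolic spacetimes}
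\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a self-adjoint realization of a Klein-Gordon operator on a globally hyperbolic spacetime. We prove that the resolvent of $H$, restricted to an arbitrarily thin neighborhood of a single Cauchy surface, determines the whole spacetime up to isometry, and the potentials up to gauge. It is enough to know the Feynman propagator there for a set of masses of positive measure. On bounded time intervals the coefficients need only be smooth. At infinite time we assume a unique continuation property, which we verify for coefficients that are analytic in $t$ for large $|t|$, and for generic smooth asymptotically static spacetimes. The proof rests on a Paley-Wiener theorem in the mass variable.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Let $M$ be a connected manifold of dimension $n\geq1$ without boundary, not necessarily compact, and let $g$ be a Lorentzian metric of signature $(-,+,\dots,+)$ on
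\[
X=\re_t\times M.
\]
Given a real one-form $A$ and a real function $V$ on $X$, we set
\[
P=\sum_{j,k}|g|^{-1/2}(\pa_j-iA_j)|g|^{1/2}g^{jk}(\pa_k-iA_k)-V .
\]
All coefficients are smooth. The operator $P$ is symmetric on $C_0^\infty(X)$ in $L^2(X)=L^2(X,d\mathrm{vol}_g)$, and $(P-m^2)u=0$ is the Klein-Gordon equation with mass $m$. We ask whether the spectral data of $P$, observed near one instant of time, determine the spacetime.

\begin{ass}\label{ass-gh}
Each slice $\{t\}\times M$ is a spacelike Cauchy surface.
\end{ass}

Every globally hyperbolic spacetime can be written in this way \cite{BeSa}. The second assumption concerns only the behavior as $|t|\to\infty$, and it is not affected by a change of the coefficients on a bounded time interval. It is stated in terms of the wave operator
\[
\tP=P+\pa_y^2\quad\text{on }\tX=X\times\re_y .
\]

\begin{ass}\label{ass-ends}
For any $a,T>0$ there is $T'>T$ with the following property. If $w\in H^1_\loc(\{|t|>T,\ y>0\})$ solves $\tP w=0$ and vanishes for $y>a$, then $w$ vanishes for $|t|>T'$.
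\end{ass}

\begin{thm}\label{thm-main}
For $j=1,2$, let $(X_j,g_j,A_j,V_j)$ satisfy Assumptions~\ref{ass-gh} and \ref{ass-ends}, and let $H_j$ be a self-adjoint extension of $P_j|_{C_0^\infty(X_j)}$. Let $U$ be an open subset of $X_1$, identified by a diffeomorphism with an open subset of $X_2$. Suppose that $U$ contains a smooth hypersurface $\Sigma$ which is a spacelike Cauchy surface of both spacetimes, and that
\begin{equation}\label{eq-data}
(H_1-z)^{-1}\f=(H_2-z)^{-1}\f\ \text{ on }U,\qquad \f\in C_0^\infty(U),\ \Im z>0 .
\end{equation}
Then there are a diffeomorphism $\Phi:X_1\to X_2$ and a function $\alpha\in C^\infty(X_1)$ with $|\alpha|=1$ such that $\Phi=\mathrm{id}$ and $\alpha=1$ on $U$, and
\[
\Phi^*g_2=g_1,\qquad \Phi^*A_2=A_1-i\alpha^{-1}d\alpha,\qquad \Phi^*V_2=V_1 .
\]
Moreover, the unitary map $f\mapsto(\alpha f)\circ\Phi^{-1}$ transforms $H_1$ into $H_2$.
\end{thm}

There is no condition on the curvature, on conjugate points, or on the size of the coefficients. The two spacetimes are not supposed to have the same asymptotics.

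We next give two classes for which Assumption~\ref{ass-ends} holds. We call a smooth function \emph{analytic in $t$} if it extends locally to a smooth function which is holomorphic in $t$. For a closed connected Riemannian manifold $(M,g_M)$ and $\mu>0$, let $\mathcal A$ be the set of \emph{asymptotically static} triples $(g,A,V)$. This means that $g$ is Lorentzian, the slices $\{t\}\times M$ are spacelike, and
\[
\sup_X\,\jap{t}^{1+\mu}\bigl(|\nabla^k(g+dt^2-g_M)|+|\nabla^kA|+|\nabla^kV|\bigr)<\infty,\quad k\geq0,
\]
where the norms and derivatives refer to $dt^2+g_M$. These seminorms make $\mathcal A$ an open subset of an affine Fr\'echet space, and hence a Baire space. All elements of $\mathcal A$ satisfy Assumption~\ref{ass-gh}. For them $P$ is essentially self-adjoint by the theorem of Nakamura-Taira \cite{NT22}, so that there is only one choice of $H$.

\begin{thm}\label{thm-ends}
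\textup{(i)} Suppose there are $c,T_0>0$ such that, for $|t|>T_0$, we have $g(\pa_t,\pa_t)\leq-c^2$ and $g,A,V$ are analytic in $t$. Then Assumption~\ref{ass-ends} holds.

\textup{(ii)} Assumption~\ref{ass-ends} holds on a residual subset of $\mathcal A$, and also on a residual subset of $\mathcal A\cap\{A=0,\ V=0\}$.
\end{thm}

Part (i) covers, for example, all spacetimes which are ultrastatic, Minkowski or de Sitter outside a bounded time interval.

The data \eqref{eq-data} can be reduced in two ways. Up to sign conventions, the boundary value $(H-m^2-i0)^{-1}$ is the \emph{Feynman propagator} of mass $m$. Each of its matrix elements exists for almost every $m$.

\begin{cor}\label{cor-feynman}
In Theorem~\ref{thm-main}, we may replace \eqref{eq-data} by the following condition: for each $\f\in C_0^\infty(U)$ and each smooth density $\psi$ with compact support in $U$,
\[
\int_U\psi\,(H_1-m^2-i0)^{-1}\f=\int_U\psi\,(H_2-m^2-i0)^{-1}\f
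\]
for a set of $m>0$ of positive Lebesgue measure.
\end{cor}

\begin{cor}\label{cor-small}
Let $(M,g_M)$ be closed. Let $P_1,P_2$ on $\re\times M$ satisfy Assumptions~\ref{ass-gh} and \ref{ass-ends}, with self-adjoint extensions $H_1,H_2$, and suppose $P_1=P_2=-\pa_t^2+\triangle_{g_M}$ for $t>T$. If \eqref{eq-data}, or the condition of Corollary~\ref{cor-feynman}, holds on some nonempty open set $U\subset\{t>T\}$, then the conclusion of Theorem~\ref{thm-main} holds.
\end{cor}

In this situation the entire history is thus determined by the Feynman propagators in an arbitrarily small region at a late time.

\begin{rem}
Assumption~\ref{ass-ends} cannot simply be deleted. Consider $(-b,1-b)\times M$, $0<b<1$, with $M$ closed and with the metric $-dt^2+g_M$. The wave operator on $(\re/\ze)\times M$ is a self-adjoint extension of $P$, and its resolvent near $t=0$ does not depend on $b$. We do not know whether the assumption can be deleted when $P_1,P_2$ are essentially self-adjoint. In particular, we prove uniqueness within a residual subset of $\mathcal A$, and not within all of $\mathcal A$.
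\end{rem}

The spectral theory of $P$ is motivated by quantum field theory; see Derezi\'nski-Siemssen \cite{DeSi} and Derezi\'nski-Ga\ss\ \cite{DeGa}. Essential self-adjointness was established on asymptotically flat spacetimes by Vasy \cite{Va}, Nakamura-Taira \cite{NT21} and Jia-Molodyk-Sussman \cite{JMS}, and on asymptotically static spacetimes in \cite{NT22}. Dang-Wrochna \cite{DaWr} showed that the resulting functional calculus yields local invariants, such as the scalar curvature at the point of observation. The corresponding global question is Gel'fand's inverse problem \cite{Ge}. In one dimension it is answered by the Borg-Marchenko theorem (see \cite{Ma}). For Riemannian manifolds it was solved by Belishev-Kurylev \cite{BeKu} with the boundary control method of Belishev \cite{Be}, combined with the unique continuation theorem of Tataru \cite{Ta95}; see \cite{KKL}. Theorem~\ref{thm-main} is a Lorentzian counterpart of these results, and we know of no earlier one. Corollary~\ref{cor-small} corresponds to the theorem of Isozaki-Kurylev-Lassas \cite{IKL} on manifolds with cylindrical ends.

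The closest work on time-dependent Lorentzian metrics uses a different kind of data. Eskin \cite{Es} extended the boundary control method to coefficients which are everywhere analytic in time. Kurylev-Lassas-Uhlmann \cite{KLU} used nonlinear waves. For the linear Lorentzian Calder\'on problem, Alexakis-Feizmohammadi-Oksanen \cite{AFO} recovered a potential under curvature bounds, and Oksanen-Rakesh-Salo \cite{ORS1,ORS2} proved uniqueness when one of the two metrics is equal or close to the Minkowski metric. Counterexamples are given in \cite{OkSa}. In these problems the waves propagate causally, so sources and observations in a set $U$ see at most $J^+(U)\cap J^-(U)$. For $U=\{|t|<\e\}$ this is $U$ itself. The region recovered in Theorem~\ref{thm-main} is therefore invisible to such data.

The usual obstacle to the boundary control method is that unique continuation across timelike surfaces may fail for smooth time-dependent coefficients \cite{AlBa}. Our main observation is that the coefficients of $\tP$ do not depend on the \emph{spacelike} variable $y$, which is dual to the mass. Tataru's theorem then applies to a certain class of timelike surfaces in $\tX$. This class is large enough to give a Paley-Wiener theorem, which reads off the time separation from the support of a solution in $y$. Self-adjointness supplies the Hilbert space structure needed to turn this into a point transformation. The representation of points by distance functions, and of these functions by multiplication operators, is adapted from the boundary control method. The use of solutions as coordinates follows Lassas-Taylor-Uhlmann \cite{LTU}.

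Section~\ref{sec-main} contains the proof of Theorem~\ref{thm-main}. Theorem~\ref{thm-ends} is proved in Section~\ref{sec-ends}, and the corollaries in Section~\ref{sec-cor}. A geometric lemma is deferred to Appendix~\ref{app-geometry}.

\section{Proof of Theorem~\ref{thm-main}}\label{sec-main}

We first fix the notation and recall some standard facts, valid under Assumption~\ref{ass-gh}. We write $I^\pm$ and $J^\pm$ for the chronological and causal future and past. For a smooth spacelike Cauchy surface $\Sigma$ we set $Y^\pm=I^\pm(\Sigma)$. Then $\Sigma$ is connected, $X$ is the disjoint union of $Y^-$, $\Sigma$ and $Y^+$, and $J^\pm(\Sigma)=Y^\pm\cup\Sigma$.

The \emph{time separation} $\tau(x,x')$ is the supremum of the lengths of the future directed causal curves from $x$ to $x'$, and it is $0$ if there are none. It is finite and continuous, and the supremum is attained by a causal geodesic if $x'\in J^+(x)\setminus\{x\}$. The relation $x'\in J^+(x)$ is closed. For compact $K$, the sets $J^\pm(K)$ are closed and the sets $J^\pm(K)\cap J^\mp(\Sigma)$ are compact. See \cite[Chapter~14]{ON} and \cite[Appendix~A.5]{BGP}.

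The metric $\tilde g=g+dy^2$ on $\tX$ is globally hyperbolic, with $\Sigma\times\re$ as a Cauchy surface. Its causal relation is given by
\begin{equation}\label{eq-causal}
(x',y')\in J^+(x,y)\iff x'\in J^+(x)\ \text{ and }\ |y-y'|\leq\tau(x,x').
\end{equation}
For $L=P$ or $L=\tP$ we use the following facts.
\begin{itemize}
\item[(W1)] The Cauchy problem for $Lu=0$ with $C_0^\infty$ data on a spacelike Cauchy surface has a unique smooth solution.
\item[(W2)] If a distribution $F$ vanishes for large $t$, then there is exactly one distribution $v$ which vanishes for large $t$ and solves $Lv=F$. We call it the \emph{advanced solution}. It is supported in $J^-(\supp F)$, and $F\in H^s_\loc$ implies $v\in H^{s+1}_\loc$. Reversing time, we obtain the \emph{retarded solution}.
\item[(W3)] If $Lv\in H^s_\loc$, and $v\in H^{s+1}_\loc$ near a spacelike Cauchy surface, then $v\in H^{s+1}_\loc$ everywhere. If $Lv=0$, and $v=0$ near such a surface, then $v=0$.
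\end{itemize}
For existence, uniqueness and supports see \cite{BGP,Ba}. The Sobolev statements follow from microlocal elliptic regularity and propagation of singularities \cite[Theorem~26.1.4]{Ho}, since every inextendible null geodesic meets every Cauchy surface.

We denote by $\one_E$ the indicator function of $E$, and also multiplication by it. Convolution always acts on the variable $y$ alone.

\subsection{Reduction to a unitary equivalence}

\begin{lem}\label{lem-unitary}
Under the hypotheses of Theorem~\ref{thm-main}, the coefficients of $P_1$ and $P_2$ agree on $U$. There is a unitary operator $W:L^2(X_1)\to L^2(X_2)$ such that $WH_1W^{-1}=H_2$ and $Wf=f$ for $f\in L^2(U)$. Moreover,
\begin{equation}\label{eq-restrict}
(Wf)|_U=f|_U,\qquad f\in L^2(X_1).
\end{equation}
\end{lem}

\begin{proof}
Let $\psi\in C_0^\infty(U)$ and $\f=(P_1-z)\psi$. By \eqref{eq-data} we have $(H_2-z)^{-1}\f=\psi$ on $U$, and hence $P_2\psi=P_1\psi$. Comparing the terms of order two, one and zero, we see that the metrics and the potentials agree on $U$. In particular, the two inner products on $L^2(U)$ agree.

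By \eqref{eq-data} and the Stieltjes inversion formula, each $\f\in C_0^\infty(U)$ has the same spectral measure for $H_1$ and for $H_2$. By polarization, the rule
\[
W\,G(H_1)\f=G(H_2)\f,\qquad \f\in C_0^\infty(U),\quad G\text{ bounded Borel},
\]
defines an isometry between the linear spans of these vectors. It intertwines the spectral projections, and it fixes $C_0^\infty(U)$.

It remains to show that the spans are dense. We drop the index $j$. Suppose $f$ is orthogonal to all $G(H)\f$. Then $G(H)f$ vanishes on $U$ for every $G$. Since $\cos(y\sqrt\lambda)$ is an entire function of $\lambda$, we may set
\[
u(\cdot,y)=\cos(y\sqrt H)\,\one_{[-N,N]}(H)f .
\]
This is a smooth function of $y$ with values in the domain of $H$. It solves $\tP u=0$, and it vanishes on $U\times\re$. Hence $u=0$ by (W3). Setting $y=0$ and letting $N\to\infty$, we obtain $f=0$.

Finally, $\jap{Wf,\f}=\jap{f,W^{-1}\f}=\jap{f,\f}$ for $f\in L^2(X_1)$ and $\f\in C_0^\infty(U)$, which is \eqref{eq-restrict}.
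\end{proof}

Our task is to show that $W$ is induced by a diffeomorphism. Replacing $t$ by $-t$ on $X_2$ if necessary, we may assume that the two time orientations agree along $\Sigma$. We fix a tubular neighborhood $U_0\subset U$ of $\Sigma$. Its two sides $U_0^\pm=U_0\cap Y_j^\pm$ then do not depend on $j$. The hypotheses are symmetric under the exchange of $X_1$ and $X_2$, and under time reversal.

\subsection{Remarks on unique continuation}

We use the following special case of the theorem of Tataru \cite{Ta95,Ta99}, Robbiano-Zuily \cite{RoZu} and H\"ormander \cite{Ho97}.

\begin{thm}\label{thm-ucp}
Let $L$ be a second order differential operator with smooth coefficients and real principal symbol $p$, defined near a point $x^0\in\re^{n_a}_{x_a}\times\re^{n_b}_{x_b}$. Suppose one of the following:
\begin{itemize}
\item[(H)] the coefficients do not depend on $x_a$;
\item[(E)] the coefficients are analytic in $x_a$, and the quadratic form $\xi_b\mapsto p(x^0,(0,\xi_b))$ is definite.
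\end{itemize}
Let $\phi$ be a smooth real function with $\phi(x^0)=0$ such that
\begin{itemize}
\item[(a)] $p(x^0,d\phi(x^0))\neq0$;
\item[(b)] no real $\xi=(0,\xi_b)\neq0$ satisfies $p(x^0,\xi)=\{p,\phi\}(x^0,\xi)=0$.
\end{itemize}
If $w\in H^1$ solves $Lw=0$ near $x^0$ and vanishes where $\phi>0$, then $x^0\notin\supp w$.
\end{thm}

The general theorem asks that $\{\phi=0\}$ be strongly pseudoconvex in $\{\xi_a=0\}$; see \cite[Section~1.2]{LaLe}, where both (H) and (E) are discussed. This consists of two inequalities, and both are void here. The first is imposed at the covectors excluded by (b). The second is imposed at common zeros of $p$ and $\{p,\phi\}$ of the form $\xi+i\lambda\,d\phi$ with $\xi$ real and $\lambda>0$. There are none by (a), because $\Im\{p,\phi\}(x^0,\xi+i\lambda\,d\phi)=2\lambda\,p(x^0,d\phi)$.

The boundary control method normally uses (E). For Theorem~\ref{thm-main} we use only (H), in the following form.

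\begin{lem}\label{lem-tilted}
Let $\beta$ be a smooth real function near $x_0\in X$ such that
\[
-1<g^{-1}(d\beta,d\beta)<0\quad\text{at }x_0 .
\]
If $w\in H^1$ solves $\tP w=0$ near $(x_0,\beta(x_0))$ and vanishes where $y>\beta(x)$, then $(x_0,\beta(x_0))\notin\supp w$.
\end{lem}

\begin{proof}
We apply Theorem~\ref{thm-ucp}(H) to $-\tP$, with $x_a=y$ and $\phi=y-\beta(x)$. The principal symbol is $p=g^{-1}(\xi,\xi)+\eta^2$, so $p(d\phi)=g^{-1}(d\beta,d\beta)+1>0$. For $\eta=0$, the equations $p=\{p,\phi\}=0$ say that $\xi$ is null and orthogonal to the timelike covector $d\beta$. This forces $\xi=0$.
\end{proof}

Condition (b) fails for the surfaces $y=\mathrm{const}$. This is why the lemma does not imply Assumption~\ref{ass-ends}.

\subsection{A Paley-Wiener theorem}

In this subsection we consider a single spacetime, and we suppose only Assumption~\ref{ass-gh}. We need three properties of $\tau$, which are proved in Appendix~\ref{app-geometry}.

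\begin{lem}\label{lem-geometry}
\textup{(i)} Let $q\in\Sigma$ and $x\in J^+(q)\setminus\{q\}$ with $\tau(q,x)=0$. Then there is a smooth curve $q_s$ in $\Sigma$, starting at $q$, such that $\tau(q_s,x)\geq\sqrt s$ for small $s>0$.

\textup{(ii)} If $\tau(q,x)>0$, then there is a smooth function $\ell$ near $x$ such that $\ell\leq\tau(q,\cdot)$, $\ell(x)=\tau(q,x)$ and $g^{-1}(d\ell,d\ell)=-1$.

\textup{(iii)} For $x\in Y^+$, the function $\tau(\cdot,x)|_\Sigma$ is not identically zero, and it determines $x$.
\end{lem}

Let $f\in L^2(X)$ be supported in $J^+(\Sigma)\cap\{t\leq T\}$ for some $T$. We denote by $v_f$ the advanced solution of
\[
\tP v_f=f\otimes\delta(y).
\]
By (W2), $v_f$ belongs to $L^2_\loc(\tX)$ and is even in $y$. For $\chi\in C_0^\infty(\re)$, the function $v_f*\chi$ is the advanced solution with source $f\otimes\chi$, so it belongs to $H^1_\loc$. By \eqref{eq-causal},
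\begin{equation}\label{eq-support}
\supp v_f\subset\bigl\{(x,y)\bigm| |y|\leq\tau(x,x')\text{ for some }x'\in J^+(x)\cap\supp f\bigr\}.
\end{equation}
The Fourier transform $\int e^{-imy}v_f\,dy$ is the advanced solution of $(P-m^2)u=f$. Thus the next result says that its exponential type in $m$ is exactly the time separation from $\supp f$.

\begin{prop}\label{prop-pw}
Let $f$ be as above, let $\omega\subset\Sigma$ be open, and let $a\geq0$. Then the following are equivalent:
\begin{itemize}
\item[(i)] $\supp v_f$ does not meet $\omega\times(a,\infty)$;
\item[(ii)] $\tau(q,x)\leq a$ for all $q\in\omega$ and $x\in\supp f$.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{eq-support}, (ii) implies (i). We suppose (i), and fix $q_*\in\omega$. We have to show that $f=0$ on the open set $O=\{x\mid\tau(q_*,x)>a\}$.

Let $\chi\in C_0^\infty((-1,0))$ and $w=v_f*\chi$. Then $w\in H^1_\loc$, we have $\tP w=0$ for $y>0$, and $\supp w$ does not meet $\omega\times(a,\infty)$. Let $K\subset\omega$ be a compact neighborhood of $q_*$ in $\Sigma$. We may assume $K\subset\{t\leq T\}$. The set $N=J^+(K)\cap\{t\leq T\}$ is compact, and we denote by $R$ the maximum of $\tau$ on $N\times N$. We consider
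\[
Z=\bigl\{(q,x,y)\bigm| q\in K,\ x\in J^+(q),\ (x,y)\in\supp w,\ y\geq0\bigr\}.
\]
By \eqref{eq-support}, we have $x\in N$, $y\leq R$ and $\tau(q,x)\leq R$ on $Z$. Since $Z$ is closed, it is compact.

We choose $b\in C^\infty(\Sigma)$ such that $b\geq a$, $b(q_*)=a$, and $b\geq2R$ on the boundary $\pa K$ of $K$ in $\Sigma$. For $\e>0$ we set $\rho(s)=\frac12(s+\sqrt{s^2+\e^2})$, so that
\[
\rho(s)>\max(s,0),\qquad 0<\rho'(s)<1 .
\]
We claim that
\begin{equation}\label{eq-claim}
\Theta(q,x,y):=y-\rho\bigl(b(q)-\tau(q,x)\bigr)\leq0\quad\text{on }Z .
\end{equation}

Suppose instead that $\Theta$ has a positive maximum $\theta$ at $(q,x,y)\in Z$. Then $y>0$. We have $q\notin\pa K$, since otherwise $y>b(q)-\tau(q,x)\geq R$. We also have $x\neq q$, since otherwise $y>b(q)\geq a$, and $(q,y)$ would lie in $\supp w\cap(\omega\times(a,\infty))$.

If $\tau(q,x)=0$, we take the curve $q_s$ of Lemma~\ref{lem-geometry}(i). For small $s>0$ we have $(q_s,x,y)\in Z$ and
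\[
b(q_s)-\tau(q_s,x)\leq b(q)+Cs-\sqrt s<b(q).
\]
Since $\rho$ is strictly increasing, this contradicts the maximality.

If $\tau(q,x)>0$, we take $\ell$ from Lemma~\ref{lem-geometry}(ii), and we set
\[
\beta(x')=\theta+\rho\bigl(b(q)-\ell(x')\bigr).
\]
For $(x',y')\in\supp w$ close to $(x,y)$ we have $(q,x',y')\in Z$, and therefore
\[
y'\leq\theta+\rho\bigl(b(q)-\tau(q,x')\bigr)\leq\beta(x').
\]
Moreover, $y=\beta(x)$ and $g^{-1}(d\beta,d\beta)=-(\rho')^2\in(-1,0)$. Lemma~\ref{lem-tilted} gives $(x,y)\notin\supp w$, which is again a contradiction. This proves \eqref{eq-claim}.

We now take $q=q_*$ in \eqref{eq-claim} and let $\e\to0$. It follows that $w=0$ on $O\times(0,\infty)$. Letting $\chi\to\delta$, we obtain the same for $v_f$. Since $v_f$ is even in $y$ and locally square integrable, it vanishes on $O\times\re$. Hence $f\otimes\delta=\tP v_f$ vanishes there as well.
\end{proof}

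\subsection{Transfer of advanced solutions}

We return to the two spacetimes. The next proposition is the only place where Assumption~\ref{ass-ends} is used.

\begin{prop}\label{prop-transfer}
Let $f\in L^2(X_1)$ have compact support in $Y_1^+$. Then $Wf$ is supported in $Y_2^+\cap\{t\leq T'\}$ for some $T'$, and $v_{Wf}=v_f$ in a neighborhood of $\Sigma\times\re$.
\end{prop}

\begin{proof}
\emph{Step 1. A cut-off in $X_1$.} We choose $\kappa\in C_0^\infty(Y_1^+\cup U_0)$ which equals $1$ near the compact set $J^-(\supp f)\cap J^+(\Sigma)$, and we set $v=\kappa v_f$. By \eqref{eq-support}, $v$ is a compactly supported $L^2$ function. It vanishes for $|y|>a$ with some $a>0$, and it equals $v_f$ near $J^+(\Sigma)\times\re$. We have
\[
\tP_1v=f\otimes\delta+r,\qquad r=[P_1,\kappa]v_f .
\]
Here $r$ is supported in $K'\times\re$, where $K'=J^-(\supp f)\cap\supp d\kappa$ is a compact subset of $U_0^-$. We may thus regard $r$ as a distribution on $\tX_2$ as well.

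\emph{Step 2. The equation in $X_2$.} Let $w=(W\otimes1)v\in L^2(\tX_2)$. This function is even in $y$ and vanishes for $|y|>a$. By \eqref{eq-restrict}, $w=v$ on $U\times\re$.

Let $\chi\in C_0^\infty(\re)$. Then $v*\chi$ is a compactly supported $H^1$ function, and $\tP_1(v*\chi)\in L^2$. By Friedrichs' lemma, there are $\f_k\in C_0^\infty(\tX_1)$ such that $\f_k\to v*\chi$ and $\tP_1\f_k\to\tP_1(v*\chi)$ in $L^2$. Since $WH_1=H_2W$, we have $\tP_2(W\otimes1)\f_k=(W\otimes1)\tP_1\f_k$ in the sense of distributions. We pass to the limit, and use that $W$ fixes $L^2(U)$. This gives
\begin{equation}\label{eq-w-chi}
\tP_2(w*\chi)=Wf\otimes\chi+r*\chi .
\end{equation}
The right hand side is in $L^2$, and $w*\chi=v*\chi$ near $\Sigma\times\re$. Hence $w*\chi\in H^1_\loc(\tX_2)$ by (W3). Letting $\chi\to\delta$ in \eqref{eq-w-chi}, we also obtain
\begin{equation}\label{eq-w}
\tP_2w=Wf\otimes\delta+r .
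\end{equation}

\emph{Step 3. Vanishing for large $|t|$.} We choose $T$ such that $K'\subset\{|t|<T\}$ in $X_2$. Let $T'$ be given by Assumption~\ref{ass-ends} for $P_2$, $a$ and $T$. If $\supp\chi\subset(-1,0)$, then $w*\chi$ solves the homogeneous equation in $\{|t|>T,\ y>0\}$, and it vanishes for $y>a$. Therefore it vanishes in $\{|t|>T',\ y>0\}$. Since $T'$ does not depend on $\chi$, the same is true of $w$. As $w$ is an even $L^2$ function, we conclude from \eqref{eq-w} that
\begin{equation}\label{eq-vanish}
w=0\quad\text{and}\quad Wf=0\qquad\text{for }|t|>T'.
\end{equation}

\emph{Step 4. Vanishing in the past.} By \eqref{eq-restrict}, $Wf$ vanishes near $\Sigma$. Let $f_-=\one_{Y_2^-}Wf$. We restrict $v$ to $U_0^-\times\re$ and extend it by zero to a function $v_-$ on $Y_2^-\times\re$. Since $\supp\kappa\cap J^-(\Sigma)$ is a compact subset of $U_0$, we have $\tP_2v_-=r$ on $Y_2^-\times\re$.

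The difference $w-v_-$ vanishes on $U_0^-\times\re$. Its extension by zero to $\tX_2$, which we call $w_-$, therefore satisfies $\tP_2w_-=f_-\otimes\delta$. By \eqref{eq-vanish}, both $w_-$ and $f_-$ vanish for large negative $t$. Thus $w_-$ is the retarded solution, and it vanishes near $\Sigma\times\re$. We apply Proposition~\ref{prop-pw} with time reversed, $\omega=\Sigma$ and $a=0$. It gives $\tau_2(x,q)=0$ for all $x\in\supp f_-$ and $q\in\Sigma$. No point $x$ of $Y_2^-$ has this property, so $f_-=0$. This proves the first assertion.

\emph{Step 5. Comparison near $\Sigma$.} By \eqref{eq-w} and \eqref{eq-vanish}, $w-v_{Wf}$ is the advanced solution on $\tX_2$ with source $r$. It is supported in the closed set $J^-(K')\times\re$, which does not meet $\Sigma\times\re$. Hence $v_{Wf}=w=v=v_f$ near $\Sigma\times\re$.
\end{proof}

\subsection{The point transformation}

Let $\{q_i\}_{i\in\na}$ be a dense sequence in $\Sigma$, and set
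\[
\iota_j:Y_j^+\to\re^{\na},\qquad \iota_j(x)=\bigl(\tau_j(q_i,x)\bigr)_{i\in\na}.
\]
These maps are continuous for the product topology. By Lemma~\ref{lem-geometry}(iii), they are injective and do not take the value $0$.

\begin{lem}\label{lem-borel}
For every Borel set $B\subset\re^\na$, we have
\begin{equation}\label{eq-borel}
W\,\one_{\iota_1^{-1}(B)}=\one_{\iota_2^{-1}(B)}\,W .
\end{equation}
\end{lem}

\begin{proof}
Proposition~\ref{prop-transfer} and density give $WL^2(Y_1^+)\subset L^2(Y_2^+)$. By symmetry we have equality, which is \eqref{eq-borel} for $B=\re^\na$. For $\omega\subset\Sigma$ open and $a\geq0$, consider the closed subsets
\[
E_j(\omega,a)=\bigl\{x\in Y_j^+\bigm|\tau_j(q,x)\leq a\text{ for all }q\in\omega\bigr\}
\]
of $Y_j^+$. Let $f\in L^2$ have compact support in $E_1(\omega,a)$. Then $v_f$ satisfies condition (i) of Proposition~\ref{prop-pw}. By Proposition~\ref{prop-transfer}, so does $v_{Wf}$, and hence $Wf$ is supported in $E_2(\omega,a)$. By density and symmetry, $W$ maps $L^2(E_1(\omega,a))$ onto $L^2(E_2(\omega,a))$. Being unitary, it intertwines the orthogonal projections onto these spaces.

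Let $\omega_k$ be a decreasing basis of open neighborhoods of $q_i$, and let $a>0$. By the continuity of $\tau_j$, the sets $E_j(\omega_k,a-1/k)$ increase to $\{x\in Y_j^+\mid\tau_j(q_i,x)<a\}$. Thus \eqref{eq-borel} holds for $B=\{s\in\re^\na\mid s_i<a\}$, the case $a\leq0$ being trivial. The class of Borel sets satisfying \eqref{eq-borel} is closed under complements, finite intersections and increasing unions. It therefore contains all Borel sets.
\end{proof}

\begin{lem}\label{lem-homeo}
There is a homeomorphism $\Phi:X_1\to X_2$, equal to the identity on $U$, such that $W\one_E=\one_{\Phi(E)}W$ for every Borel set $E\subset X_1$.
\end{lem}

\begin{proof}
Let $x\in Y_1^+$. We choose $i$, $\e>0$ and a compact neighborhood $K$ of $x$ such that $\tau_1(q_i,\cdot)\geq\e$ on $K$. Let $f=\one_K$ and $K^*=\supp Wf$. By Lemma~\ref{lem-borel} we have $\tau_2(q_i,\cdot)\geq\e$ on $K^*$, and by Proposition~\ref{prop-transfer} $t$ is bounded above on $K^*$. Hence $K^*$ is a compact subset of $Y_2^+$.

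We apply \eqref{eq-borel} to $f$ with the compact set $B=\iota_2(K^*)$. It shows that $f=0$ almost everywhere outside $\iota_1^{-1}(B)$, which is closed in $Y_1^+$. Therefore $\iota_1$ maps the interior of $K$ into $\iota_2(K^*)$. Since $\iota_2|_{K^*}$ is a homeomorphism onto its image, $\Phi=\iota_2^{-1}\circ\iota_1$ is defined and continuous near $x$. By symmetry, $\Phi$ is a homeomorphism of $Y_1^+$ onto $Y_2^+$.

For compact $E\subset Y_1^+$, the choice $B=\iota_1(E)$ in \eqref{eq-borel} gives $W\one_E=\one_{\Phi(E)}W$. This identity extends to Borel sets as in the previous proof.

Now let $x\in U\cap Y_1^+$, let $E\subset U\cap Y_1^+$ be a compact neighborhood of $x$, and let $f=\one_E$. Then $f=Wf$ vanishes almost everywhere outside $\Phi(E)$, so $x\in\Phi(E)$. Shrinking $E$, we find $\Phi(x)=x$.

Reversing time, we obtain $\Phi:Y_1^-\to Y_2^-$ with the same properties. We set $\Phi=\mathrm{id}$ on the null set $\Sigma$. The resulting bijection is the identity on the neighborhood $U$ of $\Sigma$, and hence it is a homeomorphism.
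\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

By Lemma~\ref{lem-homeo}, $W$ extends to a bijection $L^2_\loc(X_1)\to L^2_\loc(X_2)$, defined by $\one_{\Phi(K)}Wu=W(\one_Ku)$ for compact $K$. It satisfies
\begin{equation}\label{eq-module}
W(Fu)=(F\circ\Phi^{-1})\,Wu,\qquad F\in C(X_1).
\end{equation}

Let $\mathcal S_j$ be the space of smooth solutions of $P_ju=0$, and let $u\in\mathcal S_1$. If $\f\in C_0^\infty(X_1)$ equals $1$ on an open set $O$, then $P_2W(\f u)=WP_1(\f u)$ vanishes on $\Phi(O)$. Hence $P_2Wu=0$ on $X_2$. Since $Wu=u$ on $U$, the function $Wu$ is smooth by (W3). By symmetry, $W\mathcal S_1=\mathcal S_2$. Computing $W(uu')$ by \eqref{eq-module} in two ways, we obtain
\begin{equation}\label{eq-ratio}
u\cdot\bigl((Wu')\circ\Phi\bigr)=u'\cdot\bigl((Wu)\circ\Phi\bigr),\qquad u,u'\in\mathcal S_1 .
\end{equation}
This holds at every point, because both sides are continuous.

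By (W1), the value and the differential of an element of $\mathcal S_j$ at any one point can be prescribed. We fix $x\in X_1$ and choose $u_0,\dots,u_{n+1}\in\mathcal S_1$ with the following properties at $\Phi(x)$: we have $Wu_0=1$ and $Wu_k=0$ for $k\geq1$, and the covectors $d(Wu_k)$, $k\geq1$, form a real basis. Applying \eqref{eq-ratio} to $u=u_0$ and to some $u'$ with $u'(x)\neq0$, we see that $u_0(x)\neq0$. Then \eqref{eq-ratio} gives
\[
\frac{Wu_k}{Wu_0}\circ\Phi=\frac{u_k}{u_0}\quad\text{near }x .
\]
The real parts of $Wu_k/Wu_0$, $k\geq1$, are local coordinates near $\Phi(x)$. Hence $\Phi$ is smooth, and by symmetry it is a diffeomorphism.

The function $\alpha=((Wu_0)\circ\Phi)/u_0$ is smooth and nonzero near $x$. By \eqref{eq-ratio} it does not depend on $u_0$, so it is defined on all of $X_1$. From \eqref{eq-module} with $F=\f/u_0$, and a partition of unity, we obtain
\[
W\f=(\alpha\f)\circ\Phi^{-1},\qquad\f\in C_0^\infty(X_1).
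\]
In particular, $\alpha=1$ on $U$.

Thus $P_2W=WP_1$ is an identity between differential operators. The principal symbols give $\Phi^*g_2=g_1$. Consequently $\Phi$ preserves the volume, and the unitarity of $W$ gives $|\alpha|=1$. The operator $W^{-1}P_2W$ is then the Klein-Gordon operator with the coefficients $(g_1,\ \Phi^*A_2+i\alpha^{-1}d\alpha,\ \Phi^*V_2)$. It equals $P_1$, and comparison of the lower order terms completes the proof. \qed

\section{Proof of Theorem~\ref{thm-ends}}\label{sec-ends}

\subsection{Analytic ends}

The next lemma is a version of the timelike tube theorem, and its proof is the classical sweeping argument of Holmgren and John.

\begin{lem}\label{lem-tube}
Let $a,c>0$, $R>a/c$ and $I=(t_0-R,t_0+R)$. Suppose that, on $I\times M$, we have $g(\pa_t,\pa_t)\leq-c^2$ and the coefficients are analytic in $t$. If $w\in H^1_\loc(I\times M\times(0,\infty))$ solves $\tP w=0$ and vanishes for $y>a$, then $\supp w$ does not meet $\{t=t_0\}$.
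\end{lem}

\begin{proof}
Let $\zeta$ be local coordinates centered at an arbitrary point of $M$, defined near $\{|\zeta|\leq1\}$. For $\e>0$ we set
\[
\sigma(t)=c\sqrt{(t-t_0)^2+\e^2},\qquad \phi=y-\sigma(t)-a|\zeta|^2 .
\]
We claim that $\phi\leq0$ on $\supp w\cap\{|t-t_0|\leq a/c,\ |\zeta|\leq1\}$.

The part of this set where $\phi\geq0$ is compact, because $c\e\leq y\leq a$ there. If the claim fails, then $\phi$ has a positive maximum $\theta$ on it. At a maximum point we have $|t-t_0|<a/c$ and $|\zeta|<1$, since $y\leq a$. Thus $w$ vanishes near this point where $\phi>\theta$.

The nonzero covector $d\phi$ annihilates $\pa_t+\sigma'(t)\pa_y$, which is timelike since $|\sigma'|<c$. Hence $\tilde g^{-1}(d\phi,d\phi)>0$. Likewise, $\tilde g^{-1}$ is positive definite on the covectors which annihilate $\pa_t$ and $\pa_y$. We may therefore apply Theorem~\ref{thm-ucp}(E) to $\phi-\theta$, with $x_a=(t,y)$. It shows that the maximum point is not in $\supp w$, a contradiction.

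Taking $t=t_0$ and $\zeta=0$ in the claim and letting $\e\to0$, we obtain the lemma.
\end{proof}

Part (i) of Theorem~\ref{thm-ends} follows, with $T'=\max(T,T_0)+a/c+1$.

\subsection{Generic ends}

In this subsection the norms and inner products refer to the fixed metric $dt^2+g_M+dy^2$. For $k\in\ze$ and a positive integer $a$, we set
\[
I_{k,a}=(k-2a-2,\,k+2a+2),\qquad \Omega_{k,a}=I_{k,a}\times M\times(0,\infty),
\]
and $\Omega_k'=(k-1,k+1)\times M\times(0,\infty)$. Let $\{\psi_{k,l}\}_l$ be a dense sequence in $L^2(\Omega_k')$. Let $\mathcal O_{k,a}\subset\mathcal A$ be the open set of triples with $g(\pa_t,\pa_t)<-1/4$ on $\overline{I_{k,a}}\times M$. We denote by $\mathcal F_{k,a,l}$ the set of triples in $\mathcal O_{k,a}$ for which there is $w\in H^1(\Omega_{k,a})$ with
\begin{equation}\label{eq-bad}
\tP w=0,\qquad w=0\text{ for }y>a,\qquad \|w\|_{H^1}\leq1,\qquad |\jap{w,\psi_{k,l}}|\geq1 .
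\end{equation}

The set $\mathcal F_{k,a,l}$ is closed in $\mathcal O_{k,a}$. Indeed, along a convergent sequence of triples, the corresponding functions $w$ have a subsequence which converges weakly in $H^1$. All conditions in \eqref{eq-bad} pass to the limit.

The set $\mathcal F_{k,a,l}$ also has empty interior. To see this, let $\chi\in C_0^\infty(\re)$ equal $1$ on $I_{k,a}$, and let $G_\e=e^{\e\pa_t^2}$ be the Gaussian regularization in $t$. We replace each $F\in\{g,A,V\}$ by $F+\chi(t)(G_\e F-F)$. The new triples converge to the original one in $\mathcal A$ as $\e\to0$, and they are analytic in $t$ on $I_{k,a}\times M$. For small $\e$ we can apply Lemma~\ref{lem-tube} with $c=1/2$, $R=2a+1$ and any $t_0\in(k-1,k+1)$. The first two conditions in \eqref{eq-bad} then force $w=0$ on $\Omega_k'$, which is incompatible with the last.

Hence the union of all $\mathcal F_{k,a,l}$ is meagre in $\mathcal A$. We take a triple outside this union, and we verify Assumption~\ref{ass-ends}. We may assume that $a$ is an integer. There is $k_0$, depending only on $a$, $T$ and the triple, such that for $|k|\geq k_0$ the triple belongs to $\mathcal O_{k,a}$ and $\overline{I_{k,a}}\subset\{|t|>T\}$.

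Let $w$ be as in Assumption~\ref{ass-ends}, let $|k|\geq k_0$, and let $\e>0$. Since $M$ is compact, the translate $w(x,y+\e)$ belongs to $H^1(\Omega_{k,a})$. If it were nonzero on $\Omega_k'$, then after normalization it would satisfy \eqref{eq-bad} for some $l$. This is excluded. Since $\e$ is arbitrary, $w=0$ for $|t|>k_0$.

The regularization preserves the conditions $A=0$ and $V=0$, so the same proof applies to $\mathcal A\cap\{A=0,\ V=0\}$. \qed

\section{Proof of Corollaries~\ref{cor-feynman} and \ref{cor-small}}\label{sec-cor}

\subsection{Proof of Corollary~\ref{cor-feynman}}

By the spectral theorem, the function
\[
F(z)=\int_U\psi\,\bigl((H_1-z)^{-1}\f-(H_2-z)^{-1}\f\bigr),\qquad\Im z>0,
\]
is a linear combination of holomorphic functions with nonnegative imaginary part. Hence it is a quotient of bounded holomorphic functions. Such a function has nontangential boundary values almost everywhere, and it vanishes identically if these vanish on a set of positive measure \cite[Theorems~2.1 and 2.2]{Du}. Thus $F=0$, and \eqref{eq-data} holds. This argument applies to any open set $U$. \qed

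\subsection{Proof of Corollary~\ref{cor-small}}

Let $E=\{t>T\}$. We first prove a property of Reeh-Schlieder type:
\begin{equation}\label{eq-rs}
u\in L^2(E),\quad (-\pa_t^2+\triangle_{g_M}-z)u=0,\quad u|_U=0\quad\Longrightarrow\quad u=0,
\end{equation}
for every nonreal $z$. By complex conjugation we may assume $\Im z>0$.

Let $\lambda_k$ be the distinct eigenvalues of $-\triangle_{g_M}$, and let $\nu_k$ be the square root of $z+\lambda_k$ in the open first quadrant. Separating variables, we find
\[
u(T+s,\cdot)=F(s):=\sum_ke^{is\nu_k}e_k,\qquad \|u\|^2=\sum_k\frac{\|e_k\|^2}{2\Im\nu_k},
\]
where $e_k$ belongs to the $k$-th eigenspace. Since $\Im\nu_k$ is bounded, we have $\sum\|e_k\|^2<\infty$. Hence $F$ extends to an $L^2(M)$-valued function which is continuous on the closed first quadrant and holomorphic in its interior.

There is a nonempty open set $\omega\subset M$ such that $F(s)|_\omega=0$ for $s$ in a real interval. By the reflection principle, $F(s)|_\omega=0$ in the whole quadrant. Now $F(is)$, $s>0$, solves the elliptic equation $(\pa_s^2+\triangle_{g_M}-z)F(is)=0$ on the connected manifold $(0,\infty)\times M$, and it vanishes on $(0,\infty)\times\omega$. By elliptic unique continuation \cite[Section~17.2]{Ho}, it vanishes identically. Thus all $e_k$ are zero, which proves \eqref{eq-rs}.

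Let $D(z)$ be the operator on $L^2(E)$ defined by
\[
D(z)f=\bigl((H_1-z)^{-1}f-(H_2-z)^{-1}f\bigr)\big|_E .
\]
Its range consists of solutions of the equation in \eqref{eq-rs}, and $D(z)^*=D(\bar z)$. For $\Im z>0$ we have $\one_UD(z)\one_U=0$ by hypothesis. Then \eqref{eq-rs} gives $D(z)\one_U=0$, that is, $\one_UD(\bar z)=0$. A second application of \eqref{eq-rs} gives $D(\bar z)=0$, and so $D(z)=0$. Hence \eqref{eq-data} holds on $E$. Since $E$ contains a spacelike Cauchy surface of both spacetimes, Theorem~\ref{thm-main} applies. \qed

\appendix
\section{Proof of Lemma~\ref{lem-geometry}}\label{app-geometry}

(i) There is a future directed null geodesic $\gamma:[0,1]\to X$ from $q$ to $x$. Since $\dot\gamma(0)$ is null, it is not normal to $\Sigma$. Hence there is $e\in T_q\Sigma$ with $g(e,\dot\gamma(0))=1$. Let $e(r)$ be the parallel transport of $e$ along $\gamma$. We take a smooth variation $\gamma_s$ of $\gamma$ with variation field $(1-r)e(r)$, such that $q_s=\gamma_s(0)\in\Sigma$ and $\gamma_s(1)=x$. Then
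\[
\pa_s\,g(\dot\gamma_s,\dot\gamma_s)\big|_{s=0}=-2g(e(r),\dot\gamma(r))=-2 .
\]
Thus $g(\dot\gamma_s,\dot\gamma_s)=-2s+O(s^2)$, uniformly in $r$. For small $s>0$, the curve $\gamma_s$ is future directed and timelike, and its length is at least $\sqrt s$.

(ii) We use Calabi's construction of a support function. Let $\gamma$ be a maximizing timelike geodesic from $q$ to $x$. We choose a point $x_1\neq x$ on $\gamma$ such that the segment from $x_1$ to $x$ lies in a convex normal neighborhood. For $x'$ near $x$, the vector $\xi(x')=\exp_{x_1}^{-1}(x')$ is future directed and timelike. We set
\[
\ell(x')=\tau(q,x_1)+\sqrt{-g(\xi(x'),\xi(x'))} .
\]
This function is smooth, and $g^{-1}(d\ell,d\ell)=-1$ by the Gauss lemma. The number $\ell(x')$ is the length of a broken timelike geodesic from $q$ to $x'$, so $\ell(x')\leq\tau(q,x')$. For $x'=x$ this curve is $\gamma$, and equality holds.

(iii) Since $x\in I^+(\Sigma)$, the continuous function $\tau(\cdot,x)|_\Sigma$ is positive somewhere. It vanishes outside the compact set $J^-(x)\cap\Sigma$. Let $d>0$ be its maximum, and let $q$ be any point where the maximum is attained. A maximizing geodesic from $q$ to $x$ is then a longest causal curve from $\Sigma$ to $x$. By the first variation formula it is normal to $\Sigma$. Hence $x=\exp_q(d\,N_q)$, where $N_q$ is the future directed unit normal at $q$. Since $d$ and $q$ can be read off from $\tau(\cdot,x)|_\Sigma$, this function determines $x$. \qed

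\end{document}
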